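\documentclass[10pt, oneside]{amsart}
\usepackage{geometry}
\usepackage{amsthm, amsmath, amssymb, hyperref}

\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\G}{\mathcal{G}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\coker}{coker}

\newcounter{number}[section]
\renewcommand{\thenumber}{\arabic{section}.\arabic{number}}
\newcommand{\bn}{\par\medskip\noindent\refstepcounter{number}\thenumber\ }
\newcommand{\en}{\par}
\newenvironment{ntheorem}{\noindent{\sc Theorem:}\ \itshape}{\par}
\newenvironment{nlemma}{\noindent{\sc Lemma:}\ \itshape}{\par}
\newenvironment{nprop}{\noindent{\sc Proposition:}\ \itshape}{\par}
\newenvironment{ndefn}{\noindent{\sc Definition:}\ \itshape}{\par}
\newenvironment{ncor}{\noindent{\sc Corollary:}\ \itshape}{\par}
\newenvironment{nproof}{\noindent{\sc Proof:}}{\mbox{}\hfill\rule[-.2ex]{.25em}{1.8ex}\par}

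\title[Minimal systems with exponential growth in cohomology]{Minimal dynamical systems on manifolds with exponential growth in cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $L \in \GL(n,\Z)$. We show that $L$ is induced by a minimal homeomorphism of the $n$-torus if and only if $1$ is an eigenvalue of $L$ and every irreducible factor of its characteristic polynomial has a root on the unit circle. From dimension five on, a minimal homeomorphism of a torus therefore need not be quasi-unipotent, which answers a question of dos Santos and Urz\'ua-Luz. The second condition alone characterizes the automorphisms of first cohomology induced by minimal $C^\infty$ diffeomorphisms of closed manifolds. In each higher degree, every $L$ occurs as a direct summand of the map induced by such a diffeomorphism, and from degree three on the manifold can be simply connected. These smooth examples are skew products over an odd dimensional sphere. As an application, we determine the possible $K$-groups of crossed products by minimal homeomorphisms of tori.
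\end{abstract}
\maketitle

\parskip1ex
\parindent0.8em
\setcounter{section}{-1}

\section{Introduction}

Crossed products by minimal homeomorphisms have long served as test cases for the classification programme for simple nuclear $\mathrm{C}^*$-algebras. For infinite compact metric spaces of finite dimension, Andrew Toms and Wilhelm Winter classified those crossed products in which projections separate tracial states \cite{TW}. Karen Strung \cite{Str} then treated the nonuniquely ergodic diffeomorphisms of odd dimensional spheres due to Alistair Windsor \cite{Win}, by passing to the product with an auxiliary system, and Huaxin Lin removed the condition on projections in general \cite{Lin}.

To know which $\mathrm{C}^*$-algebras these theorems describe, one has to know which minimal homeomorphisms exist. By the exact sequence of Mihai Pimsner and Dan Voiculescu \cite{PV}, the $K$-theory of $\mathcal{C}(X)\rtimes_h\Z$ is computed from the map that $h$ induces on the $K$-theory of $X$. With this in mind, Robin Deeley, Ian Putnam and Strung ask which automorphisms a minimal homeomorphism can induce \cite[Question B]{DPS}. They realize many automorphisms of finite order, in $K$-theory and in cohomology, both on manifolds and on more general spaces.

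On closed manifolds the classical examples are all \emph{quasi-unipotent}: each eigenvalue of the induced map is a root of unity. The diffeomorphisms of Albert Fathi and Michael Herman \cite{FH} and of Windsor, obtained by the conjugation method of Dmitri Anosov and Anatole Katok \cite{AK}, are isotopic to the identity. The skew products of Harry Furstenberg \cite{Fur} are unipotent. Herman \cite{Her} and Mary Rees \cite{Ree} found minimal systems of positive entropy, but these too are isotopic to the identity. Nathan dos Santos and Richard Urz\'ua-Luz proved that for $n\le4$ the linear parts of minimal homeomorphisms of $\T^n$ are exactly the quasi-unipotent matrices with eigenvalue $1$, and they left open whether this remains true for $n>4$ \cite{SU}. There is reason to expect that it would, since expansion tends to produce orbits which are not dense. For instance, Rufus Bowen showed that the minimal sets of an Anosov diffeomorphism are zero dimensional \cite{Bow}, and Ricardo Ma\~n\'e extended this to expansive homeomorphisms \cite{Mane}.

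In this paper we show that minimality is compatible with exponential growth in cohomology, and we find the exact restriction in degree one. Say that $L\in\GL(n,\Z)$ has \emph{no hyperbolic factor} if each irreducible factor over $\mathbb{Q}$ of its characteristic polynomial has a root of modulus one. We prove that $L$ is induced by a minimal homeomorphism of $\T^n$ if and only if it has no hyperbolic factor and has $1$ as an eigenvalue (Theorem~\ref{tori}). The first new cases appear on $\T^5$, for example with characteristic polynomial
\[ (z-1)(z^4-z^3-z^2-z+1), \]
whose largest root is the Salem number $1.722\ldots$. After adding an identity block we obtain minimal $C^r$ diffeomorphisms of tori for any finite $r$ (Theorem~\ref{Cr}).

If the manifold is allowed to vary, we can work with $C^\infty$ diffeomorphisms. An automorphism of $\Z^d$ is the map induced on $H^1(M;\Z)$ by a minimal $C^\infty$ diffeomorphism of some closed manifold $M$ if and only if it has no hyperbolic factor (Theorem~\ref{H1}). In each degree $k\ge2$, every automorphism of $\Z^d$ occurs as a direct summand, and for $k\geq3$ it does so on a simply connected manifold (Theorem~\ref{Hk}). To our knowledge these are the first minimal homeomorphisms of closed manifolds with an eigenvalue off the unit circle. When there is such an eigenvalue, every smooth map in the homotopy class has positive entropy, by Yosef Yomdin's theorem \cite{Yom}. Finally, Corollary~\ref{Ktheory} lists the $K$-groups of crossed products by minimal homeomorphisms of $\T^n$, and shows that some of these algebras arise from no quasi-unipotent homeomorphism of the same torus.

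As in \cite{FH} and the work of Eli Glasner and Benjamin Weiss \cite{GW}, we find minimal maps by a category argument in the closure of a set of conjugates. On a torus, an orbit can be steered into a given open set by a slow drift in the directions that are neither exponentially expanded nor contracted. The drift has to begin long in advance, so it depends on the initial point at an exponentially small scale. This is harmless in the uniform topology but gives no control on derivatives. In the smooth case we therefore add two auxiliary factors. The first carries a circle action and regulates the speed of a flow in the fibres, which lets us suspend part of the expansion for as long as we like. The second stores the information about the initial point, and the drift depends on that point only through what is stored. Our use of different average speeds along different orbits owes much to the examples of Windsor and Herman. The storing is done with commutators of elementary matrices, in the manner of Michael Ben-Or and Richard Cleve \cite{BC}.

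\section{Hyperbolic factors}

\bn\label{centre}
We write $\T=\R/\Z$. Closed manifolds are smooth and connected, and orbits are two-sided. For $A\in\GL(d,\Z)$, let $\R^d=E\oplus E'$ be the invariant splitting in which the eigenvalues of $A$ on $E$ have modulus one and those on $E'$ do not. The norm of $A^k|_E$ grows at most polynomially in $|k|$.

If $A$ has no hyperbolic factor, then the image of $E$ is dense in $\T^d$. Indeed, its closure is an invariant subtorus. The automorphism of the quotient torus has no eigenvalue of modulus one, and its characteristic polynomial divides that of $A$, so the quotient is trivial.
\en

\bn\label{obstruction}
The next result combines the semiconjugacy argument of John Franks \cite{Fra} with Bowen's theorem, and we do not claim it as new. Here $H^1$ denotes \v{C}ech cohomology.

\begin{nprop}
Let $h$ be a minimal homeomorphism of a compact metric space $X$ with $H^1(X;\Z)\cong\Z^d$. Then $h^*$ has no hyperbolic factor.
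\end{nprop}

\begin{nproof}
Suppose that an irreducible factor $p$ has no root of modulus one. Then $\ker p(h^*)$ is a nonzero invariant subgroup. Representing a basis by maps to $\T$, we get $\xi:X\to\T^e$, $e\ge1$, which is injective on $H^1$ and satisfies $\xi\circ h=A\xi+\eta$. Here $A\in\GL(e,\Z)$ has no eigenvalue of modulus one and $\eta:X\to\R^e$ is continuous. Summing geometric series on the contracted and expanded subspaces gives a continuous $u:X\to\R^e$ with $u\circ h-Au=\eta$. The map $\xi'=\xi-u$ is homotopic to $\xi$ and satisfies $\xi'\circ h=A\xi'$. Its image is a minimal set of an Anosov automorphism, hence is zero dimensional \cite{Bow, Mane}. Thus $\xi'$ induces zero on $H^1$, a contradiction.
\end{nproof}
\en

\bn\label{drift}
Vectors in $E$ lie on almost invariant sequences and on almost invariant loops. We use the sequences for homeomorphisms and the loops for diffeomorphisms.

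\begin{nlemma}
For every $\delta>0$ there are $N\in\mathbb{N}$ and linear maps $P_k:E\to E$, $k\in\Z$, such that $P_0=\id$, $P_k=0$ for $|k|\ge N$, and $\|P_{k+1}-AP_k\|<\delta$ for all $k$.
\end{nlemma}

\begin{nproof}
Let $\zeta_1,\dots,\zeta_e$ be the eigenvalues of $A|_E$, with multiplicity. For $M\in\mathbb{N}$ consider the real polynomial
\[ p(z)=\prod_{i=1}^e\Big(1-\frac1M\sum_{j=1}^M(\zeta_iz)^j\Big)=\sum_{k\ge0}a_kz^k. \]
We have $a_0=1$ and $|a_k|\le2^e/M$ for $k\ge1$, and $p(A^{-1})=0$ on $E$ by the Cayley--Hamilton theorem. For $k\ge0$ put $P_k=\sum_{j=0}^ka_jA^{k-j}$. Then $P_{k+1}-AP_k=a_{k+1}\id$, and $P_k=0$ for $k\ge eM$. The same construction for $A^{-1}$ gives $a'_k$ and $P_k'$. With $P_{-k}=P'_k$ we have $P_{-k}-AP_{-k-1}=-a'_{k+1}A$. Now take $M$ large.
\end{nproof}
\en

\bn\label{loops}
\begin{nlemma}
For every $c\in E$ and $\alpha\in\T$ there are $\alpha_j\to\alpha$ and smooth maps $c_j:\T\to E$ such that $c_j(0)=c$ and $c_j(\,\cdot+\alpha_j)-Ac_j\to0$ in the $C^\infty$ topology.
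\end{nlemma}

\begin{nproof}
Let $V$ be the set of $c\in E\otimes\mathbb{C}$ with the following property: for every nonempty open interval $I\subset\T$, every $r\in\mathbb{N}$ and every $\epsilon>0$, there are $\beta\in I$ and a smooth $\tilde c:\T\to E\otimes\mathbb{C}$ with $\tilde c(0)=c$ and $\|\tilde c(\,\cdot+\beta)-A\tilde c\|_{C^r}<\epsilon$. The inequality persists for all $\beta$ in a subinterval of $I$, so $V$ is closed under addition. By taking real parts, it is enough to show that $V$ contains every $c$ with $(A-\zeta)^Jc=0$, where $|\zeta|=1$. We use induction on $J$, the case $J=0$ being trivial.

Choose $n\in\mathbb{N}$ with $nI=\T$. There is $\beta\in I$ for which $\omega=e^{2\pi in\beta}$ is different from $\zeta$ but as close to it as we wish. Working in the generalized eigenspace of $\zeta$, put
\[ c'=(\omega-\zeta)(\omega-A)^{-1}c,\qquad \tilde c(t)=e^{2\pi int}c'. \]
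Then $\tilde c(t+\beta)-A\tilde c(t)=(\omega-\zeta)e^{2\pi int}c$, which we may assume has $C^r$ norm less than $\epsilon/2$. With $\tilde c$ fixed, this bound holds for all $\beta$ in a subinterval $I'$. The vector $c-c'=(\omega-A)^{-1}(\zeta-A)c$ is annihilated by $(A-\zeta)^{J-1}$. Apply the induction hypothesis to it with $I'$ and $\epsilon/2$, and add the resulting map to $\tilde c$.
\end{nproof}
\en

\section{Existence of minimal homeomorphisms of tori}

\bn\label{baire}
Let $M$ be a closed manifold and let $\G$ be a closed subgroup of its group of homeomorphisms, or of its group of $C^r$ diffeomorphisms, $1\le r\le\infty$. We recall the category argument of \cite{FH}. Conjugates are taken in $\G$.

\begin{nlemma}
Let $\mathcal{M}\subset\G$. Suppose that for every $F\in\mathcal{M}$ and every nonempty open $U\subset M$, each neighbourhood of $F$ contains a conjugate of an element of $\mathcal{M}$ all of whose orbits meet $U$. Then every $F\in\mathcal{M}$ is a limit of minimal elements of $\G$.
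\end{nlemma}

\begin{nproof}
The closure of the set of conjugates of elements of $\mathcal{M}$ is a Baire space. The maps in it whose orbits all meet $U$ form an open subset, by compactness of $M$. This subset is dense: to approximate $HFH^{-1}$, apply the hypothesis to $F$ and $H^{-1}(U)$. Intersect over a countable base of sets $U$.
\end{nproof}
\en

\bn\label{C0}
\begin{nprop}
Let $A\in\GL(d,\Z)$ have no hyperbolic factor, let $v\in\Z^d$, and let $\alpha$ be irrational. Then
\[ f:\T\times\T^d\to\T\times\T^d,\qquad f(t,x)=(t+\alpha,Ax+tv), \]
is a uniform limit of minimal homeomorphisms.
\end{nprop}

\begin{nproof}
We may assume $d\ge1$. We apply Lemma~\ref{baire} to $\mathcal{M}=\{f\}$. Let $U$ contain $J\times B(x_*,2\rho)$, the product of an open interval and an open ball, and let $\delta>0$. By \ref{centre} there is a finite set $C\subset E$ such that each $x\in\T^d$ satisfies $x+c\in B(x_*,\rho)$ for some $c\in C$. Let $l$ be its cardinality and let $\kappa\ge1$ bound the norms of its elements. Take $N$ and $P_k$ from Lemma~\ref{drift}. Since the rotation is minimal, there are integers $N<k_1<k_2<\cdots$ with $k_i\alpha\in J$ whose consecutive differences are bounded and greater than $2N$. Write $f^{k_i}(0,x)=(k_i\alpha,\Phi_i(x))$. The map $\Phi_i$ is affine with linear part $A^{k_i}$.

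Let $m$ be a large integer, to be fixed below, and put
\[ D=9^dm,\qquad T=k_D+N,\qquad Q=\max_{|k|\le T}\|A^k|_E\|, \]
\[ \epsilon=\frac{1}{4\kappa Q\max_k\|P_k\|},\qquad \eta=\frac{\rho}{2\max_{0\le k\le T}\|A^k\|}. \]
Observe that $Q$ and $1/\epsilon$ are bounded by polynomials in $m$. Let $d_*$ be the quotient metric on $\T^d$ coming from the norm
\[ \|e+e'\|_*=\max\{\epsilon|e|,\,|e'|/\eta\},\qquad e\in E,\ e'\in E'. \]
Choose a maximal set $\{x_j\}$ with mutual $d_*$-distances at least $1$. The closed unit balls $B_j$ around these points cover $\T^d$. Comparing volumes in $\R^d$, at most $9^d$ of the points lie in any closed ball of radius $4$. So we can colour them with $9^d$ colours in such a way that points of the same colour are more than $4$ apart. Colour the indices $1,\dots,D$ as well, using each colour $m$ times.

Fix $j$. Choose a $\rho/(2Q)$-net in the Euclidean ball of radius $1/\epsilon$ in $E$, with cardinality at most $(1+4Q/(\epsilon\rho))^d$, and let $X_j\subset\T^d$ be its translate by $x_j$. By the choice of $Q$ and $\eta$, for each $x\in B_j$ there is $x'\in X_j$ such that $\Phi_i(x)$ and $\Phi_i(x')$ are at most $\rho$ apart for every $i\le D$.

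Run through the $m$ indices $i$ that have the colour of $x_j$. At each of them choose $c_{ij}\in C$ so that $\Phi_i(x')+c_{ij}\in B(x_*,\rho)$ for at least the fraction $1/l$ of those $x'\in X_j$ which have not yet been dealt with. At most $(1-1/l)^m(1+4Q/(\epsilon\rho))^d$ points remain. We fix $m$ so large that this number is less than $1$.

Let $\psi_j(x)=\max\{0,\min\{1,2-d_*(x,x_j)\}\}$, and define $c_i:\T^d\to E$ by $c_i=\sum_j\psi_jc_{ij}$, summing over the $x_j$ with the colour of $i$. The summands have disjoint supports, so
\[ |c_i(x)|\le\kappa,\qquad |c_i(x+e)-c_i(x)|\le2\kappa\epsilon|e|\quad(e\in E). \]
By construction,
\begin{equation}\label{hit}
\text{for every $x\in\T^d$ there is $i\le D$ with }\Phi_i(x)+c_i(x)\in B(x_*,2\rho).
\end{equation}

Take an open interval $I\ni0$ whose translates $I+k\alpha$, $0\le k\le T$, are disjoint, and a continuous $\lambda:I\to[0,1]$ with compact support and $\lambda(0)=1$. Define
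\[ H(f^k(t,x))=f^k(t,x)+\Big(0,\ \lambda(t)\sum_{i=1}^DP_{k-k_i}c_i(x)\Big),\qquad t\in I,\ 0\le k\le T, \]
and let $H$ be the identity elsewhere. At most one summand is nonzero, and none is when $k=0$ or $k=T$. On each fibre, $H$ lifts to a map $y\mapsto y+w(y)$ of $\R^d$, where $w$ is $\Z^d$-periodic, takes values in $E$, and has Lipschitz constant at most $2\kappa\epsilon Q\max_k\|P_k\|=1/2$ along $E$. The lift is therefore a bijection of each coset of $E$. Hence $H$ is a continuous bijection, and so a homeomorphism.

At the point $f^k(t,x)$ with $t\in I$ and $0\le k<T$, the maps $Hf$ and $fH$ differ by
\[ \lambda(t)\sum_{i=1}^D(P_{k+1-k_i}-AP_{k-k_i})c_i(x), \]
and elsewhere they agree. Again at most one summand is nonzero, so $HfH^{-1}$ is uniformly within $\kappa\delta$ of $f$. Here $\kappa$ does not depend on $\delta$.

By (\ref{hit}), the open set $\bigcup_{i\le D}f^{-k_i}(H^{-1}(U))$ contains $\{0\}\times\T^d$, hence $I'\times\T^d$ for some open interval $I'$. Every orbit of $f$ meets this set. Thus every orbit of $HfH^{-1}$ meets $U$.
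\end{nproof}
\en

\section{Skew products over a circle action}\label{skew}

Throughout this section and the next, $r\in\{1,2,\dots,\infty\}$ is fixed. Let $P$ be a closed manifold, $f$ a $C^\infty$ diffeomorphism of $P$, and $\varphi$ a $C^\infty$ flow commuting with $f$. We write $f_s=f\circ\varphi_s$.

\bn\label{central}
\begin{ndefn}
A smooth function $\chi:P\to\R$ is stationary if $\chi\circ f_s=\chi$ for some $s\in[-1,1]$.

A $C^r$ flow $(h^\tau)_{\tau\in\R}$ on $P$ is almost central if there is $s\in[-1,1]$ such that the following holds. For every $\alpha\in\T$ there are $\alpha_j\to\alpha$ and flows $(h^\tau_{j,t})_{\tau\in\R}$, $t\in\T$, such that $h^\tau_{j,t}(p)$ is $C^r$ in $(\tau,t,p)$, $h^\tau_{j,0}=h^\tau$, and the maps
\[ (\tau,t,p)\mapsto h^\tau_{j,t+\alpha_j}\circ f_s\circ h^{-\tau}_{j,t}(p) \]
converge to $(\tau,t,p)\mapsto f_s(p)$ in the $C^r$ topology on compact sets.

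We denote by $G(P)$ the group generated by all maps $h^\tau$ belonging to almost central flows.
\end{ndefn}

A $C^r$ flow which commutes with $f_s$ for some $s\in[-1,1]$ is almost central: take $h^\tau_{j,t}=h^\tau$. The only other examples we need are translations, which are handled by Lemma~\ref{loops}. It is essential that different flows and functions may use different values of $s$.
\en

\bn\label{base}
Let $B$ be a closed manifold of dimension at least two with a smooth free circle action $(R_t)_{t\in\T}$, such as $\T^2$ or $S^3$. Let $\G$ be the group of $C^r$ diffeomorphisms of $B\times P$ which permute the fibres $\{b\}\times P$. A \emph{model} is an element of $\G$ of the form
\[ F_{\alpha,\sigma}(b,p)=(R_\alpha b,\,f_{\sigma(b)}(p)), \]
where $\alpha\in\T$ and $\sigma:B\to\R$ is smooth and $R$-invariant, with $\min\sigma<-1$ and $\max\sigma>1$. Every model is isotopic to $\id_B\times f$.

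The next lemma says that an arbitrarily small perturbation of a model can change its speed $\sigma$ by a large amount, up to conjugacy.

\begin{nlemma}
Let $\U\subset\G$ be an open set containing a model. Let $b_1,\dots,b_D\in B$ lie on distinct $R$-orbits, let $O_1,\dots,O_l\subset B$ be nonempty and open, and let $s\in[-1,1]$. Then there are a model $F'=F_{\alpha',\sigma'}$ with $\alpha'$ irrational and a $C^\infty$ diffeomorphism $H(b,p)=(\Theta(b),\varphi_{u(b)}(p))$ such that
\begin{enumerate}
\item[\textup{(i)}] $HF'H^{-1}\in\U$,
\item[\textup{(ii)}] $H$ is the identity on each fibre $\{b_i\}\times P$,
\item[\textup{(iii)}] $\sigma'=s$ near $b_1$,
\item[\textup{(iv)}] every $R$-orbit meets each $\Theta^{-1}(O_j)$.
\end{enumerate}
\end{nlemma}

\begin{nproof}
The set $\U$ contains a model $F_{\alpha,\sigma}$ with $\alpha$ rational, say with denominator $q$. Choose $\kappa>1$ such that $\{\sigma>\kappa\}$ and $\{\sigma<-\kappa\}$ are nonempty, and include these two sets among the $O_j$.

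We first find a diffeomorphism $\Theta_0$ which commutes with $R_{1/q}$, fixes each $b_i$ and satisfies (iv), following \cite{FH}. The quotient $B_q$ of $B$ by $R_{1/q}$ is again a circle bundle. For each $j$ choose finitely many closed discs in $B_q$, images of local sections, which together meet every circle. Each disc meets a circle at most once. So, by cutting the discs one after another into small overlapping discs and rotating the pieces, we may assume that all the discs are disjoint and miss the images of the $b_i$. Disjoint discs can be shrunk towards points, and finitely many points can be moved at will in a connected manifold of dimension at least two. Hence an isotopy of $B_q$ fixing the images of the $b_i$ carries the $j$th family into the image of $O_j$, for all $j$. Lift the isotopy to $B$ and let $\Theta_0$ be its final map.

The function $\sigma_0=\sigma\circ\Theta_0$ is $R_{1/q}$-invariant, and on every $R$-orbit it takes values above $\kappa$ and below $-\kappa$. Let $\sigma'$ be a smooth $R$-invariant function with range $[-\kappa,\kappa]$ which equals $s$ near $b_1$. Write $\langle\,\cdot\,\rangle$ for the average along $R$-orbits. On each orbit, the function
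\[ \R\ni\theta\mapsto\langle\sigma_0e^{\theta\sigma_0}\rangle/\langle e^{\theta\sigma_0}\rangle \]
has positive derivative, and its limits at $\pm\infty$ are the extreme values of $\sigma_0$ on that orbit. By the implicit function theorem there is a smooth $R$-invariant function $\theta$ for which $w=e^{\theta\sigma_0}/\langle e^{\theta\sigma_0}\rangle$ satisfies $\langle\sigma_0w\rangle=\sigma'$.

Since $\langle w\rangle=1$, there is a unique smooth function $a$ with $\langle a\rangle=0$ whose derivative along the action is $w-1$. By uniqueness it is $R_{1/q}$-invariant. Add an $R$-invariant function to arrange $a(b_i)=0$ for all $i$. Then $\Psi(b)=R_{a(b)}b$ is a diffeomorphism which preserves each orbit, has derivative $w$ along it, fixes each $b_i$ and commutes with $R_{1/q}$. Put $\Theta=\Theta_0\Psi^{-1}$. Then (iv) holds, and a change of variables gives
\[ \langle\sigma\circ\Theta\rangle=\langle\sigma_0w\rangle=\sigma'. \]

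As $\Theta$ commutes with $R_\alpha$, the map
\[ F''(b,p)=(\Theta R_{\alpha'}\Theta^{-1}b,\,f_{\sigma(b)}(p)) \]
belongs to $\U$ for all $\alpha'$ near $\alpha$. Take $\alpha'$ Diophantine. Expanding in Fourier series along the orbits, we obtain a smooth solution $u$ of
\[ u\circ R_{\alpha'}-u=\sigma\circ\Theta-\sigma'. \]
Add an $R$-invariant function to arrange $u(b_i)=0$ for all $i$. This gives (ii). The equation for $u$ says that $HF'=F''H$, which gives (i).
\end{nproof}
\en

\bn\label{realize}
\begin{nlemma}
Let $b_1,\dots,b_D\in B$ lie on distinct $R$-orbits and let $g_1,\dots,g_D\in G(P)$. For every open set $\U\subset\G$ containing a model, there are a model $F'$ and $H\in\G$ such that $HF'H^{-1}\in\U$ and $H(b_i,p)=(b_i,g_i(p))$ for all $i$ and $p$.
\end{nlemma}

\begin{nproof}
The tuples $(g_1,\dots,g_D)$ for which the statement holds are closed under products. Indeed, having found $H_1$ for one tuple, we find $H_2$ for another using the open set $H_1^{-1}\U H_1$, and take $H=H_1H_2$. So we may assume that $g_1=h^1$ for an almost central flow and that $g_i=\id$ for $i>1$. Let $s$ be as in Definition~\ref{central}.

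By Lemma~\ref{base} (i)--(iii), we may also assume that $\U$ contains a model $F_{\alpha,\sigma}$ with $\sigma=s$ on an invariant neighbourhood of $b_1$. Shrink this neighbourhood so that it misses the other $b_i$ and has the form $\T\times\Delta$, with $\Delta$ an open disc, $R$ acting by translation, and $b_1=(0,0)$. Let $\rho$ be a smooth compactly supported function on $\Delta$ with $\rho(0)=1$. Put
\[ H_j(t,y,p)=(t,y,h^{\rho(y)}_{j,t}(p)) \]
on $\T\times\Delta\times P$, and extend by the identity. By Definition~\ref{central}, $H_jF_{\alpha_j,\sigma}H_j^{-1}\to F_{\alpha,\sigma}$. Take $j$ large.
\end{nproof}
\en

\section{A criterion for minimality}

\bn\label{setting}
Let $K$ be a closed manifold with a $C^\infty$ diffeomorphism $f$ and a commuting $C^\infty$ flow $\varphi$. In this section we assume that
\begin{enumerate}
\item[(a)] every orbit of $G(K)$ is dense in $K$,
\item[(b)] the functions $\chi\circ g$, with $\chi$ stationary and $g\in G(K)$, separate the points of $K$.
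\end{enumerate}
Let $Z$ be a closed manifold of dimension $m\ge\max\{3,\dim K+1\}$. We apply Section~\ref{skew} to $P=K\times Z$, with $f$ and $\varphi$ acting trivially on $Z$. Two kinds of elements of $G(P)$ will be used.

First, if $h$ is an almost central flow on $K$ and $\rho:Z\to\R$ is smooth, then $(v,z)\mapsto(h^{\tau\rho(z)}(v),z)$ is an almost central flow on $P$. Taking products, for each $g\in G(K)$ we get an element of $G(P)$ which preserves $z$, equals $g\times\id$ where $\rho=1$, and is the identity where $\rho=0$. In particular, $g\times\id\in G(P)$.

Second, let $X$ be a smooth vector field on $Z$. For $a=\chi\circ g$ as in (b), the group $G(P)$ contains
\begin{equation}\label{write}
(v,z)\mapsto(v,\exp(a(v)X)(z)).
\end{equation}
When $g=\id$, this map belongs to a flow commuting with some $f_s$, $s\in[-1,1]$. The general case follows on conjugating by $g\times\id$.
\en

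\bn\label{good}
Call a compact set $C\subset P$ \emph{good} if the following holds: whenever $\U\subset\G$ is an open set containing a model and $U\subset B\times P$ is an open set containing $\{b\}\times C$ for some $b$, there is a conjugate of a model in $\U$ all of whose orbits meet $U$.

\begin{nlemma}
Let $C\subset P$ be compact.
\begin{enumerate}
\item[\textup{(i)}] If every neighbourhood of $C$ contains a good set, then $C$ is good.
\item[\textup{(ii)}] $P$ is good.
\item[\textup{(iii)}] If $g\in G(P)$ and $g^{-1}(C)$ is good, then $C$ is good.
\item[\textup{(iv)}] Let $g_1,\dots,g_D\in G(P)$. If $\bigcup_{i=1}^D(\Phi_i\times\id)(g_i^{-1}(C))$ is good for all diffeomorphisms $\Phi_1,\dots,\Phi_D$ of $K$, then $C$ is good.
\end{enumerate}
\end{nlemma}

\begin{nproof}
Part (i) is immediate. For the rest, let $\U$ and $U$ be as in the definition. By compactness, $U\supset O\times C$ for a nonempty open set $O\subset B$.

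For (ii), apply Lemma~\ref{base} to $O$. Each orbit of $R_{\alpha'}$ is dense in its $R$-orbit, so it meets $\Theta^{-1}(O)$. Thus every orbit of $HF'H^{-1}$ meets $O\times P$.

For (iii), apply Lemma~\ref{realize} to $g$ and a point $b\in O$. Then $H^{-1}\U H$ contains a model and $H^{-1}(U)\supset\{b\}\times g^{-1}(C)$. Use that $g^{-1}(C)$ is good, and conjugate back by $H$.

For (iv), choose $b_1,\dots,b_D\in O$ on distinct $R$-orbits and take $H_1$ from Lemma~\ref{realize}. The set $H_1^{-1}(U)$ contains $O_i\times g_i^{-1}(C)$ for some open $O_i\ni b_i$. Apply Lemma~\ref{base} to $H_1^{-1}\U H_1$ and the sets $O_i$, obtaining a model $F'$ and a diffeomorphism $H_2$. Put $H=H_1H_2$ and fix $b\in B$.

There are integers $k_i$ such that $H_2(F')^{k_i}$ carries $\{b\}\times P$ onto a fibre over $O_i$. It does so by a map of the form $\Phi_i^{-1}\times\id$, because $H_2$ and $F'$ act on fibres through $f$ and $\varphi$. If $C'$ is the union in (iv) for these $\Phi_i$, then
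\[ \{b\}\times C'\subset\bigcup_{i=1}^D(F')^{-k_i}(H^{-1}(U)). \]
Choose an open set $V\supset\{b\}\times C'$ whose closure lies in the right hand side. Then
\[ \U'=\Big\{F\in H^{-1}\U H\ \Big|\ \overline V\subset\bigcup_{i=1}^DF^{-k_i}(H^{-1}(U))\Big\} \]
is open and contains $F'$. Since $C'$ is good, $\U'$ contains a conjugate $F$ of a model all of whose orbits meet $V$. They all meet $H^{-1}(U)$, so $HFH^{-1}$ is as required.
\end{nproof}
\en

\bn\label{graphs}
\begin{nlemma}
Identify an open subset of $Z$ with $\R^m$ by a chart. The graph of every continuous map $K\to\R^m$ is good.
\end{nlemma}

\begin{nproof}
Let $Z_0$ be a compact neighbourhood of $0$. There are diffeomorphisms $k_1,\dots,k_D$ of $Z$, each a product of time-one maps of vector fields, with $\bigcup_ik_i^{-1}(Z_0)=Z$. Constants are stationary, so $\id\times k_i\in G(P)$ by (\ref{write}). For these elements and $C=K\times Z_0$, the union in Lemma~\ref{good} (iv) is always $P$. Hence $K\times Z_0$ is good, and so is $K\times\{0\}$ by Lemma~\ref{good} (i).

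Let $\mathcal{H}$ be the group of homeomorphisms of $K\times\R^m$ which agree on each compact set with some element of $G(P)$. Put $z_0=1$. For $a\in\mathcal{C}(K,\R)$, $1\le i\le m$ and $0\le j\le m$ with $j\neq i$, let $e_{ij}(a)$ be the homeomorphism of $K\times\R^m$ that replaces the coordinate $z_i$ by $z_i+a(v)z_j$. Then
\[ e_{ij}(a+a')=e_{ij}(a)e_{ij}(a'),\qquad e_{ij}(aa')=[e_{ik}(a),e_{kj}(a')], \]
where $k\in\{1,\dots,m\}\setminus\{i,j\}$. Such a $k$ exists since $m\ge3$. Therefore the functions $a$ for which all $e_{ij}(a)$ lie in $\mathcal{H}$ form a ring $\mathcal{A}$. In (\ref{write}), take $X$ equal to $z_j\,\partial/\partial z_i$ on a large ball. This shows that $\mathcal{A}$ contains all the functions $\chi\circ g$, including the real constants. By (b) and the Stone--Weierstrass theorem, $\mathcal{A}$ is dense in $\mathcal{C}(K,\R)$.

The graph of $(a_1,\dots,a_m)\in\mathcal{A}^m$ is the image of $K\times\{0\}$ under $e_{10}(a_1)\cdots e_{m0}(a_m)$, so it is good by Lemma~\ref{good} (iii). The general case follows from Lemma~\ref{good} (i).
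\end{nproof}
\en

\bn\label{criterion}
\begin{ntheorem}
Suppose that $(K,f,\varphi)$ satisfies \textup{(a)} and \textup{(b)}, and let $B$ and $Z$ be as in \textup{\ref{base}} and \textup{\ref{setting}}. Then $\id_B\times f\times\id_Z$ is isotopic to a minimal $C^r$ diffeomorphism of $B\times K\times Z$ which is a skew product over $B$.
\end{ntheorem}

\begin{nproof}
We show that $C=K_0\times Z_0$ is good whenever $K_0\subset K$ and $Z_0\subset Z$ are compact with nonempty interior. By Lemma~\ref{baire}, every model is then a limit of minimal elements of $\G$, and those close enough to the model are isotopic to it.

Choose a chart $\R^m\subset Z_0$. By (a) there are $k_1,\dots,k_l\in G(K)$ such that the interiors of the sets $k_j^{-1}(K_0)$ cover $K$. For $1\le i\le m$, the first construction in \ref{setting} provides $g_i\in G(P)$ such that, for $1\le j\le l$,
\[ g_i(v,z)=(k_j(v),z)\quad\text{whenever }z\in[0,l]^m\text{ and }z_i=j. \]

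Let $\Phi_1,\dots,\Phi_m$ be any diffeomorphisms of $K$. Since $m>\dim K$, we can cover $K$ by $m$ finite families of closed sets of arbitrarily small diameter, with the sets in each family pairwise disjoint. (Take the closed stars of the barycentres of a fine triangulation in its second barycentric subdivision, sorted by the dimension of the simplex.) If the diameters are small enough, then for each set $Q$ of the $i$th family there is $j_i(Q)$ with
\[ \Phi_i^{-1}(Q)\subset k_{j_i(Q)}^{-1}(K_0). \]
By Tietze's theorem there is a continuous $\psi:K\to[0,l]^m$ whose $i$th coordinate equals $j_i(Q)$ on each $Q$ in the $i$th family. For $v$ in such a set $Q$,
\[ g_i(\Phi_i^{-1}(v),\psi(v))=(k_{j_i(Q)}\Phi_i^{-1}(v),\psi(v))\in C. \]
So $\bigcup_i(\Phi_i\times\id)(g_i^{-1}(C))$ contains the graph of $\psi$, and it is good by Lemma~\ref{graphs} and Lemma~\ref{good} (i). By Lemma~\ref{good} (iv), $C$ is good.
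\end{nproof}
\en

\section{Main results}

The conditions below depend only on characteristic polynomials, so it does not matter whether a matrix describes the action on $H^1$ or on its dual.

\bn\label{tori}
\begin{ntheorem}
A matrix $L\in\GL(n,\Z)$, $n\ge1$, is induced by a minimal homeomorphism of $\T^n$ if and only if $1$ is an eigenvalue of $L$ and $L$ has no hyperbolic factor.
\end{ntheorem}

\begin{nproof}
A minimal homeomorphism has no fixed point, so its Lefschetz number $\det(1-L)$ vanishes. The second condition is necessary by Proposition~\ref{obstruction}. Conversely, if $1$ is an eigenvalue then $L$ fixes a primitive character of $\T^n$. In suitable coordinates, $L(t,x)=(t,Ax+tv)$ with $v\in\Z^{n-1}$, and $A$ has no hyperbolic factor. Apply Proposition~\ref{C0}, noting that uniformly close maps are homotopic.
\end{nproof}
\en

\bn\label{Cr}
\begin{ntheorem}
Let $A\in\GL(d,\Z)$ have no hyperbolic factor and let $1\le r<\infty$. Then $A\oplus1_{d+7}$ is induced by a minimal $C^r$ diffeomorphism of $\T^{2d+7}$.
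\end{ntheorem}

\begin{nproof}
Let $K=\T^d\times\T\times\R\mathrm{P}^1\cong\T^{d+2}$, with coordinates $(x,w,y)$, $y\in\R\cup\{\infty\}$, and put $f(x,w,y)=(Ax,w,y)$. Let $\psi$ be the flow of $\sin(2\pi w)\,\partial/\partial w$ on $\T$. For a large constant $\Lambda$ define
\[ \varphi_s(x,w,y)=(x,\psi_s(w),e^{\Lambda u_s(w)}y),\qquad u_s(w)=\int_0^s\cos(2\pi\psi_t(w))\,dt. \]
This flow commutes with $f$. We verify (a) and (b). The result then follows from Theorem~\ref{criterion} with $B=\T^2$ and $Z=\T^{d+3}$.

For $c\in E$, translation of $x$ by $\tau c$ is an almost central flow with $s=0$. Indeed, let $h^\tau_{j,t}$ be translation by $\tau c_j(t)$, with $c_j$ from Lemma~\ref{loops}. The composition in Definition~\ref{central} is $f$ followed by translation by $\tau(c_j(t+\alpha_j)-Ac_j(t))$. Also, every smooth flow in the variables $(w,y)$ commutes with $f$. As $E$ is dense in $\T^d$, (a) holds.

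Every smooth function of $(w,y)$ is stationary. For (b), it is therefore enough to find, given $x'\ne x''$, an element of $G(K)$ which sends $(x',1/4,0)$ and $(x'',1/4,0)$ to points with different last coordinates. Choose a smooth $\eta:\T^d\to\R$ with $\eta(x')\ne\eta(x'')$. Let $J\subset(0,1/2)$ be a compact interval around $1/4$ whose images $\psi_k(J)$, $k\in\Z$, are disjoint, and let $\rho$ be smooth with support in $J$ and $\rho(1/4)=1$. Put
\[ \nu(x,w)=\sum_{k\in\Z}\eta(A^{-k}x)\,(\rho\,e^{\Lambda u_k})(\psi_{-k}(w)). \]
On $J$ the flow $\psi_t$ converges exponentially to $1/2$ as $t\to\infty$ and to $0$ as $t\to-\infty$, so $u_k+|k|$ is uniformly bounded there. The derivatives up to order $r$ of $A^{-k}$, $\psi_{-k}$ and $u_k$ grow at most exponentially in $|k|$, at rates independent of $\Lambda$. Hence the $C^r$ norm of the $k$th term is $O(e^{(\Lambda_0-\Lambda)|k|})$, where $\Lambda_0$ depends only on $r$ and $A$. Taking $\Lambda>\Lambda_0$ makes $\nu$ a $C^r$ function for every $\eta$.

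From $u_{k+1}=u_k+u_1\circ\psi_k$ we get $\nu(Ax,\psi_1(w))=e^{\Lambda u_1(w)}\nu(x,w)$. So the $C^r$ flow
\[ h^\tau(x,w,y)=(x,w,y+\tau\nu(x,w)) \]
commutes with $f_1$. Since $\nu(x,1/4)=\eta(x)$, the map $h^1$ is as required.
\end{nproof}
\en

\bn\label{H1}
The constant $\Lambda$ above grows with $r$. To reach $r=\infty$, we replace the series $\nu$ by the holonomy of a flat torus bundle.

\begin{ntheorem}
For $L\in\GL(d,\Z)$, $d\ge1$, the following are equivalent.
\begin{enumerate}
\item[\textup{(i)}] $L$ has no hyperbolic factor.
\item[\textup{(ii)}] There is a minimal $C^\infty$ diffeomorphism $F$ of a closed manifold $M$ with $(H^1(M;\Z),F^*)\cong(\Z^d,L)$.
\item[\textup{(iii)}] There is a minimal homeomorphism $h$ of a compact metric space $X$ with $(H^1(X;\Z),h^*)\cong(\Z^d,L)$.
\end{enumerate}
\end{ntheorem}

\begin{nproof}
Clearly (ii) implies (iii), and (iii) implies (i) by Proposition~\ref{obstruction}. Assume (i) and let $A$ be the transpose of $L$. On the torus $N=(\T^d)^4$, with coordinates $x=(x_0,x_1,x_2,x_3)$, let $e_{ij}(a)$ be the automorphism replacing $x_i$ by $x_i+ax_j$. Let $\Gamma$ be the group generated by the $e_{ij}(a)$ with $1\le i\le3$, $0\le j\le3$, $i\ne j$ and $a\in\Z[A]$. It is finitely generated, since $\Z[A]$ is a finitely generated abelian group. It is perfect, since $e_{ij}(a)=[e_{ik}(a),e_{kj}(1)]$ for $k\in\{1,2,3\}\setminus\{i,j\}$. As $A^{-1}\in\Z[A]$, it contains
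\[ \gamma=\operatorname{diag}(1,A^{-1},A,1)=e_{12}(A^{-1})e_{21}(-A)e_{12}(A^{-1}-1)e_{21}(1)e_{12}(-1). \]

Take finitely many generators of $\Gamma$, and for each of them one relation expressing it as a product of commutators. This presents a perfect group $\pi$ mapping onto $\Gamma$. Choose a closed oriented $4$-manifold $Y$ with $\pi_1(Y,y_0)=\pi$, and let $K\to Y$ be the associated flat bundle with fibre $N$ and holonomy group $\Gamma$. The automorphism $\operatorname{diag}(A,A,A,A)$ commutes with $\Gamma$, so it defines a fibrewise diffeomorphism $f$ of $K$. We have $\pi_1(K)=\Z^{4d}\rtimes\pi$. Abelianizing kills $\pi$ and the coordinates $x_1,x_2,x_3$, and nothing else. Hence $(H^1(K;\Z),f^*)\cong(\Z^d,L)$.

The horizontal lift of any flow on $Y$ commutes with $f$. Take an embedded loop through $y_0$ with holonomy $\gamma$, and a flow on $Y$ which rotates a tubular neighbourhood of this loop with period one. Let $\varphi$ be its horizontal lift. Over a small ball $\Delta\ni y_0$, in the flat trivialization $\Delta\times N$,
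\[ f_1(y,x_0,x_1,x_2,x_3)=(y,Ax_0,x_1,A^2x_2,Ax_3). \]
Consequently $\rho(y)\xi(x_1)$ is stationary whenever $\rho$ and $\xi$ are smooth and $\rho$ has compact support in $\Delta$.

Using horizontal lifts, $G(K)$ can carry any fibre onto the fibre over $y_0$. Using rotations along embedded loops through $y_0$, it can act on that fibre by any element of $\Gamma$. Moreover, for $c\in E^4$ the flow $(y,x)\mapsto(y,x+\tau\rho(y)c)$ is almost central with $s=0$. This follows from Lemma~\ref{loops}, as in the proof of Theorem~\ref{Cr}. Since $E^4$ is dense in $N$, (a) holds.

For (b), take two distinct points and move the first into the fibre over $y_0$. If the second now lies in another fibre, some $\rho(y)$ separates them. Otherwise they are $(y_0,x)$ and $(y_0,x')$ with $x_j\ne x_j'$ for some $j$. Applying $e_{1j}(1)$ if $x_1=x_1'$, we may assume $x_1\ne x_1'$. Then some $\rho(y)\xi(x_1)$ separates them.

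Apply Theorem~\ref{criterion} with $r=\infty$ to $M=S^3\times K\times S^{4d+5}$. The projection to $K$ induces an isomorphism on $H^1$, so (ii) holds.
\end{nproof}
\en

\bn\label{Hk}
In the next statement, a direct summand is understood to be invariant with an invariant complement. Coefficients are in $\Z$.

\begin{ntheorem}
Let $g$ be an orientation-preserving $C^\infty$ diffeomorphism of a closed oriented manifold $N$, and let $j\ge1$. There is a minimal $C^\infty$ diffeomorphism $F$ of a closed manifold $M$ such that $(H^i(N),g^*)$ is a direct summand of $(H^{i+j}(M),F^*)$ for every $i$. If $j\ge2$, then $M$ can be taken simply connected.

In particular, for $k\ge2$ every $L\in\GL(d,\Z)$ is a direct summand of the map induced on $H^k$ by a minimal $C^\infty$ diffeomorphism of a closed manifold, which can be taken simply connected if $k\ge3$.
\end{ntheorem}

\begin{nproof}
Let $Y=(S^1\times S^{2j+1})\,\#\,(S^j\times S^{j+2})$. Let $K'\to Y$ be the flat bundle with fibre $N$ which has holonomy $g^{-1}$ around the circle of the first summand and is trivial over the second summand. Denote by $\bar g$ the diffeomorphism acting as $g$ on each fibre.

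In the first summand choose a tube $S^1\times\Delta$, with radial coordinate $\varrho\in[0,4]$ on the disc $\Delta$. Let $\vartheta$ be the horizontal lift of the rotation of the tube with period one, so that $\bar g\vartheta_1=\id$ over the tube. Choose smooth functions $a_0,a_1$ of $\varrho$ such that $a_0=1$ on $[0,1]$, $a_0=0$ on $[3/2,4]$, $a_1=1$ on $[0,2]$ and $a_1=0$ on $[3,4]$. Over the tube put
\[ f=\bar g\,\vartheta_{a_0(\varrho)},\qquad\varphi_s=\vartheta_{s(a_1(\varrho)-a_0(\varrho))}, \]
and elsewhere put $f=\bar g$ and $\varphi_s=\id$. These maps commute, and they are all the identity where $\varrho<1$.

If $j=1$, let $K=K'$. If $j\ge2$, then $\pi_1(K')$ is generated by loops in the region $\varrho<1$. As $K'$ is orientable and has dimension at least four, surgery on finitely many circles in that region produces a simply connected manifold $K$. We extend $f$ and $\varphi$ by the identity.

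Let $W\subset K$ be the connected open set obtained from the region $\varrho<2$. Then $f_1=\id$ on $W$. So smooth flows with compact support in $W$ are almost central, and smooth functions with compact support in $W$ are stationary. Horizontal lifts of flows with compact support in the connected set $Y\setminus\{\varrho\le3/2\}$ commute with $f$, and they can move any point outside $W$ into $W$. Thus $G(K)$ is transitive, and both (a) and (b) follow. Theorem~\ref{criterion} gives a minimal $C^\infty$ diffeomorphism $F$ of $M=S^3\times K\times S^{\dim K+1}$ isotopic to $\id\times f\times\id$. Since $K$ is a factor of the product, $(H^*(K),f^*)$ is a direct summand of $(H^*(M),F^*)$.

The second summand of $Y$ contains spheres $S^j$ and $S^{j+2}$ with trivial normal bundles which meet transversally in one point. Collapsing the complement of a tubular neighbourhood of $S^{j+2}\times N$ and forgetting the coordinate in $S^{j+2}$ gives the second of the maps
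\[ S^j\times N\longrightarrow K\longrightarrow(S^j\times N)/(\{\mathrm{pt}\}\times N), \]
the first being the inclusion. Both intertwine $f$ with $\id\times g$. In reduced cohomology of degree $i+j$, their composition identifies the group of the last space with the K\"unneth summand $H^i(N)$ of $H^{i+j}(S^j\times N)$. This gives the required splitting.

For the last statement, take $j=k-1$, $N=\T^{d+1}$, and $g$ linear with $g^*=L\oplus\det L$ on $H^1(N)$.
\end{nproof}
\en

\bn\label{Ktheory}
We return to crossed products. For $L\in\GL(n,\Z)$, let $L_0$ and $L_1$ be the induced automorphisms of the even and odd parts of the exterior algebra of $\Z^n$.

\begin{ncor}
The pairs of $K$-groups of the $\mathrm{C}^*$-algebras $\mathcal{C}(\T^n)\rtimes_h\Z$, with $h$ minimal, are exactly the pairs
\[ K_i\cong\coker(1-L_i)\oplus\ker(1-L_{1-i}),\qquad i=0,1, \]
where $L\in\GL(n,\Z)$ has $1$ as an eigenvalue and has no hyperbolic factor.

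For infinitely many $n$, one of these algebras is not stably isomorphic to the crossed product by any quasi-unipotent homeomorphism of $\T^n$.
\end{ncor}

\begin{nproof}
The $K$-theory of $\T^n$ is naturally the exterior algebra of $H^1(\T^n;\Z)$. The Pimsner--Voiculescu sequence \cite{PV} exhibits $K_i$ as an extension of the free abelian group $\ker(1-L_{1-i})$ by $\coker(1-L_i)$. So the first statement follows from Theorem~\ref{tori}. In particular, the rank of $K_0$ is the dimension of the fixed space of $L$ in $\bigwedge^*\mathbb{Q}^n$.

There are Salem numbers $\lambda$ of arbitrarily large degree $2m$. The conjugates of $\lambda$ are $\lambda^{\pm1}$ and $e^{\pm2\pi i\theta_j}$, where $1,\theta_1,\dots,\theta_{m-1}$ are rationally independent \cite[Chapter III]{Sal}. Let $n=2m+1$, and let $L$ be the direct sum of $1$ and the companion matrix of $\lambda$. A product of distinct conjugates equals $1$ only if they come in inverse pairs, so the rank is $2^{m+1}=2^{(n+1)/2}$.

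Now let $L$ be quasi-unipotent, with Jordan decomposition $L=SV$, where $S$ has finite order $q$ and $V$ is unipotent. The logarithm of the largest order of a torsion element of $\GL(n,\mathbb{Q})$ is $O(\sqrt{n\log n})$ \cite{LN}. Since $\det(1+S^j)\ge0$ for all $j$, the fixed space of $S$ in $\bigwedge^*\mathbb{Q}^n$ has dimension
\[ \frac1q\sum_{j=0}^{q-1}\det(1+S^j)\ge\frac{2^n}{q}. \]
The Jordan blocks of $V$ on this space have size at most $n^2$. The rank is therefore at least $2^n/(qn^2)$, which exceeds $2^{(n+1)/2}$ for large $n$.
\end{nproof}
\en

\section{Outlook}

Theorem~\ref{tori} settles the problem for homeomorphisms of tori in every dimension, but for diffeomorphisms of tori our results are not complete. Theorem~\ref{Cr} adds $d+7$ dimensions and gives a different map for each finite $r$, while the manifolds of Theorem~\ref{H1} are not tori. We do not know whether every minimal $C^\infty$ diffeomorphism of a torus is quasi-unipotent, nor whether every minimal $C^1$ diffeomorphism of $\T^5$ is.

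Theorem~\ref{Hk} shows that there is no analogue of Proposition~\ref{obstruction} in higher degrees, but it prescribes neither the manifold nor the complementary summand. For a given diffeomorphism of a simply connected closed manifold of high dimension, one may ask whether the vanishing of the Lefschetz numbers of all its iterates already implies that it is isotopic to a minimal one. Theorem~\ref{criterion} offers an approach to a stable version of this question, since it only requires a representative of the isotopy class and a commuting flow satisfying (a) and (b).

Finally, we have not controlled the invariant measures. All the crossed products arising here are classified by their Elliott invariants \cite{Lin}. To turn Corollary~\ref{Ktheory} into a list of the $\mathrm{C}^*$-algebras themselves, it remains to find the tracial state spaces and pairings that occur for each $L$.

\end{document}
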